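\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\les}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Glassey conjecture on Kerr black holes]
{Fractional derivatives of time-dependent order and the Glassey conjecture on Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

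\begin{abstract}
We prove the Glassey conjecture on the exterior of every subextremal Kerr black hole. For wave equations such as $\Box_gu=|\pa_tu|^p$, small data give global solutions when $p>2$, with no symmetry assumption. When $1<p\le2$, we obtain matching lower and upper bounds for the lifespan. The existence proof combines local energy estimates with a fractional chain rule, following the approach of Hidano and Wang to the half wave equation. On a black hole, trapping makes the local energy estimate lose regularity, and a nonlinear term containing $\pa u$ leaves no room for a loss. We show that the loss is at most the square root of the logarithm of the frequency, and we compensate for it by letting the order of differentiation decrease in time at a rate set by the solution.
\end{abstract}

\maketitle

\section{Introduction}
We study small solutions of the Cauchy problem
\begin{equation}\label{eq-main}
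\begin{cases}
\Box_gu=F(\pa u),\quad t>0,\ x\in\Sigma,\\
u(0)=u_0,\quad \pa_tu(0)=u_1,
\end{cases}
\end{equation}
on the exterior of a Kerr black hole with mass $M$ and rotation parameter $|a|<M$. The model nonlinear terms are $c_1|\pa_tu|^p+c_2|\nabla u|^p$ with $p>1$.

On the Minkowski space $\R^{1+n}$, the Glassey conjecture asserts that $1+2/(n-1)$ is the critical power for global existence of small solutions. For $n=3$ this power is $2$, and the conjecture is a theorem: see \cite{John}, \cite{Zhou} for blow up, \cite{Sid}, \cite{HWY} for existence with radial data, and \cite{HT}, \cite{Tz} for general data. Wang \cite{W1}, \cite{W2} extended the existence part to asymptotically flat manifolds and exterior domains on which the local energy estimate holds without loss. That hypothesis fails on black holes because of trapped null geodesics \cite{Sb}.

For the nonlinear term $|u|^p$, the loss caused by trapping can be afforded, and global existence above the Strauss exponent on slowly rotating Kerr black holes was proved in \cite{LMSTW}. For smooth functions of $\pa u$ whose quadratic part satisfies a null condition, global existence is due to Luk \cite{Luk} when $|a|\ll M$, and to Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT1}, \cite{DHRT2}, who treat quasilinear equations and all $|a|<M$. These proofs spend many derivatives to obtain decay in time, so they do not apply to $|\pa_tu|^p$ with $p$ close to $2$. See also \cite{Hintz} for a recent approach to nonlinear waves in the presence of trapping. In the opposite direction, Lai and Zhou \cite{LZ} proved blow up for $F=|\pa_tu|^p$ on the Schwarzschild space-time ($a=0$), for $p=2$ and a range of smaller powers.

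We address three questions: (i) global existence for all $p>2$, which to our knowledge was open even for $a=0$; (ii) the sharp lower bound of the lifespan for $1<p\le2$; (iii) blow up for $1<p\le2$ on rotating black holes.

Let us fix the setting. Put
$$
\Delta_r=r^2-2Mr+a^2,\quad \rho^2=r^2+a^2\cos^2\theta,\quad
\cA=\frac{(r^2+a^2)^2}{\Delta_r}-a^2\sin^2\theta,
$$
and let $r_+$ be the larger root of $\Delta_r$. In Boyer--Lindquist coordinates $(\tau,r,\theta,\varphi)$, $r>r_+$, the wave operator is given by
\begin{equation}\label{eq-BL}
\rho^2\Box_g=\cA\pa_\tau^2+\frac{4Mar}{\Delta_r}\pa_\tau\pa_\varphi+\frac{a^2}{\Delta_r}\pa_\varphi^2-\pa_r\Delta_r\pa_r-\Delta_{\Sp^2}.
\end{equation}
Fix any $r_0>r_+$ sufficiently close to $r_+$. Let $0\le\chi_0(r)\le1$ be smooth, equal to $1$ near $r_+$ and to $0$ for $r\ge r_0$, and set
$$
t=\tau-\int_r^\infty\chi_0(r')\frac{2Mr'}{\Delta_{r'}}dr',\qquad
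\phi=\varphi-\int_r^\infty\chi_0(r')\frac{a}{\Delta_{r'}}dr'.
$$
In these coordinates the metric is stationary and smooth up to the future event horizon, and the level sets of $t$ are spacelike. Regarding $(r,\theta,\phi)$ as polar coordinates of $x$, we identify each level set with $\Sigma=\{x\in\R^3:|x|\ge r_+\}$, and we write $\pa=(\pa_t,\nabla_x)$. No boundary condition is needed at $r=r_+$.

We measure regularity by
$$
\|f\|_{\cH^s}=\|rf\|_{H^s([r_+,\infty)\times\Sp^2)},
$$
where the cylinder carries the product metric. For integers $k\ge0$, this norm is equivalent to $\sum_{|\alpha|\le k}\|Z^\alpha f\|_{L^2(\Sigma)}$, where $Z=(\nabla_x,\,x\wedge\nabla_x)$.

\begin{defi}
Let $p>1$. A real function $F\in C^1(\R^4)\cap C^2(\R^4\setminus\{0\})$ has the property $(F)_p$ if
\begin{equation}\label{eq-F}
|F^{(k)}(y)|\le C|y|^{p-k},\qquad k=0,1,2,\quad y\ne0.
\end{equation}
\end{defi}

The following theorem answers (i) and (ii).

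\begin{thm}\label{th-1}
Let $|a|<M$, let $F$ have the property $(F)_p$ with $p>1$, and let
$$3/2<s_1<s_0<\min(2,p+1/2).$$
There are constants $\ep_0,c,C>0$ such that, whenever
$$\|u_0\|_{\cH^{s_0+1}}+\|u_1\|_{\cH^{s_0}}\le\ep\le\ep_0,$$
the problem \eqref{eq-main} has a unique solution with $\pa u\in C([0,T_\ep);\cH^{s_0})$, where
\begin{equation}\label{eq-life}
T_\ep=\begin{cases}
\infty,&p>2,\\
\exp(c/\ep),&p=2,\\
c\,\ep^{-(p-1)/(2-p)},&1<p<2.
\end{cases}
\end{equation}
Moreover, $\|\pa u(t)\|_{\cH^{s_1}}+\|r\pa u(t)\|_{L^\infty}\le C\ep$ for $0\le t<T_\ep$.
\end{thm}

\begin{rem}
Apart from angular regularity, no weight is imposed on the data. The case $p=2$ gives almost global existence for every quadratic form $F$, without a null condition, for $u_0$ with slightly more than $5/2$ derivatives.
\end{rem}

The proof starts from the scheme of Hidano and Wang \cite{HW}, which builds on \cite{KSS} and \cite{HWY}. A fractional chain rule and a weighted Sobolev inequality place $F(\pa u)$ in the dual of the local energy space. This scheme handles the region of large $r$.

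Near the trapped set, we have to put $F(\pa u)$ in $L^1_tH^s$ instead. The usual argument then needs $b^{p-1}\in L^1_t$, where $b(t)$ is the local $L^\infty$ norm of $\pa u(t)$. Local energy estimates give only $b\in L^2_t$, which is insufficient for $p<3$.

We overcome this in two steps. First, at frequency $2^j$ the local energy estimate loses only a factor $j^{1/2}$ (Lemma \ref{lem-log}). We deduce this from the estimates of Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRSR} and of Dyatlov \cite{Dy}. Second, we estimate $\pa u(t)$ at the order $s(t)$ defined by
$$s(0)=s_0,\qquad s'(t)=-Kb(t)^{2(p-1)},$$
with $K$ large. On a time interval where the weight $2^{js(t)}$ drops by a factor $2$, the $L^2_t$ norm of $b^{p-1}$ equals $(Kj)^{-1/2}$. This cancels the loss and leaves the small factor $K^{-1/2}$. The total decrease of $s(t)$ is small because $b$ is small in $L^2_t\cap L^\infty_t$.

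Both steps have predecessors. A local energy estimate with logarithmic loss on the Schwarzschild space-time appears in \cite{MMTT}, and Burq, Guillarmou and Hassell \cite{BGH} balanced such a loss against time intervals of logarithmic length to prove Strichartz estimates. Sobolev indices that decrease in time come from the theory of equations with log-Lipschitz coefficients \cite{BC}, \cite{CL}.

Our second theorem answers (iii). It shows that $p=2$ is critical and that \eqref{eq-life} is sharp up to the value of $c$.

\begin{thm}\label{th-2}
Let $|a|<M$, $1<p\le2$ and $F=|\pa_tu|^p$. Let $\psi\in C_0^\infty(\{r>r_0\})$ be nonnegative and not identically zero. There is $C>0$ with the following property. If $0<\ep\le1$ and $u\in C([0,T];H^1)\cap C^1([0,T];L^2)$ solves \eqref{eq-main} with $(u_0,u_1)=(0,\ep\psi)$ and $\pa_tu\in L^\infty$, then
$$
T\le\begin{cases}
\exp(C/\ep),&p=2,\\
C\ep^{-(p-1)/(2-p)},&1<p<2.
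\end{cases}
$$
\end{thm}

Section \ref{sec-chain} contains the function spaces and the chain rule. In Section \ref{sec-st} we state the known linear estimates that we use, and derive from them the estimate of time-dependent order, Proposition \ref{prp-lose}. Theorems \ref{th-1} and \ref{th-2} are proved in Sections \ref{sec-ex} and \ref{sec-bu}. Throughout,
$$
\ga=\frac{p-1}2,\qquad A_T=1+\int_0^T(1+t)^{1-p}dt,\qquad B_R=\{x\in\Sigma:r\le R\}.
$$
We write $L^q_TX=L^q(0,T;X)$ and $L^qX=L^q(0,\infty;X)$. Implicit constants never depend on $T$.

\section{Fractional chain rule}\label{sec-chain}

\subsection{Function spaces}
Let $S_j$, $j\ge1$, be the usual smooth Fourier cutoffs to $|\xi|\les2^j$ on $\R^3$. Put $P_1=S_1$ and $P_j=S_j-S_{j-1}$ for $j\ge2$.

We cover $\Sigma$ by the cells $\Sigma_i=\{i\le r-r_+\le i+2\}$, $i\ge0$. A translation in $r$ identifies each cell with the annulus $\mathcal O=\{1\le|y|\le3\}$, and Sobolev norms on $\Sigma_i$ are taken through this identification. Let $\mathcal E$ be Stein's extension operator for $\mathcal O$, followed by a compactly supported cutoff. It is bounded on $L^\infty$ and on every $H^s$, $s\ge0$. For a function $f$ on $\Sigma$, set
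$$
f^{(i)}=\mathcal E(f|_{\Sigma_i}),\qquad c_{ij}(f)=\|P_jf^{(i)}\|_{L^2(\R^3)}.
$$
Then
\begin{equation}\label{eq-c}
c_{ij}(f)\les2^{-kj}\|f\|_{H^k(\Sigma_i)},\qquad k\ge0.
\end{equation}

An integer $i_0$, depending only on the metric, will be fixed in Section \ref{sec-LE}. Put $R=r_++i_0+2$, so that $B_R$ is the union of the cells with $i\le i_0$. We separate these cells from the others by defining
$$
[f]_j^2=\sum_{i\le i_0}c_{ij}(f)^2,\qquad
[f]_{j,\mu}^2=\sum_{i>i_0}i^{2+2\mu}c_{ij}(f)^2,\qquad
\br f_j^2=[f]_j^2+[f]_{j,0}^2.
$$
The localization property of Sobolev norms gives
\begin{equation}\label{eq-norm}
\|f\|_{\cH^s}^2\simeq\sum_j2^{2js}\br f_j^2,\qquad\text{uniformly for }0\le s\le3.
\end{equation}
By Bernstein's inequality, $\|f\|_{L^\infty(\Sigma_i)}\les\sum_j2^{3j/2}c_{ij}(f)$. Hence, for $s_1>3/2$,
\begin{equation}\label{eq-Sob}
\|rf\|_{L^\infty}\les\|f\|_{\cH^{s_1}},\qquad
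\|f\|_{L^\infty(B_R)}^2\les\sum_j2^{2js_1}j^{-1}[f]_j^2.
\end{equation}

Finally, let $\zeta_i(r)$ be a partition of unity subordinate to the cells, with uniformly bounded derivatives. Then $f=\sum_{l\ge1}Q_lf$, where
$$
Q_l=Q_l'+Q_l'',\qquad Q_l'f=\sum_{i\le i_0}\zeta_iP_lf^{(i)},\qquad Q_l''f=\sum_{i>i_0}\zeta_iP_lf^{(i)}.
$$
For integers $k\ge0$, these pieces satisfy
\begin{equation}\label{eq-Q}
\|Q_l'f\|_{\cH^k}\les2^{kl}[f]_l,\qquad
\|r^\mu Q_l''f\|_{\cH^k}\les2^{kl}[f]_{l,\mu}.
\end{equation}

\subsection{The chain rule on $\R^3$}

\begin{lem}\label{lem-chain}
Let $F$ have the property $(F)_p$, and let $3/2<\si<\min(2,p+1/2)$. For Schwartz functions $f:\R^3\to\R^4$, we have
$$\|F(f)\|_{H^\si}\les\|f\|_{L^\infty}^{p-1}\|f\|_{H^\si}.$$
\end{lem}

\begin{rem}
For $\si<p$, which suffices when $p>3/2$, this is the chain rule of \cite[Lemma 2.3]{HW}; see also \cite{GOV}. The range $\si<p+1/2$ is known for powers of real or complex functions \cite{Kateb}, \cite{PT}. We give a proof by differences that covers vector-valued functions. Its use of intervals of monotonicity is a standard device in the theory of composition operators; see the survey \cite{BS}.
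\end{rem}

\begin{proof}
The functions $\la^{-p}F(\la\,\cdot)$ satisfy \eqref{eq-F} uniformly, so we may assume $\|f\|_{L^\infty}=1$. The $L^2$ bound is then clear. Since $|\xi|^{2\si}\simeq\sum_k|\xi_k|^{2\si}$, it is enough to prove $\|F(f)\|_{\dot H^\si(\R)}\les\|f\|_{\dot H^\si(\R)}$ for Schwartz functions of one variable with $|f|\le1$.

Choose $q\le p$ with $\si-1/2<q<\si$, and put $\alpha=2(\si-q)\in(0,1)$. After cutting $F$ off outside the unit ball, we may assume that $F$ is globally Lipschitz and satisfies \eqref{eq-F} with $q$ in place of $p$. Thus
\begin{equation}\label{eq-second}
|F(y+z)+F(y-z)-2F(y)|\les\min(|z|^2|y|^{q-2},|z|^q).
\end{equation}
As $1<\si<2$, Plancherel's theorem shows that $\|v\|_{\dot H^\si(\R)}^2$ is a constant multiple of each of
$$
\iint\frac{|v(x+h)+v(x-h)-2v(x)|^2}{|h|^{1+2\si}}dxdh,\qquad
\iint\frac{|v(x+h)-v(x)-hv'(x)|^2}{|h|^{1+2\si}}dxdh.
$$
We use the first expression for $F(f)$, and replace $f(x\pm h)$ in it by $f(x)\pm hf'(x)$. Since $F$ is Lipschitz, the error is controlled by the second expression for $f$. Applying \eqref{eq-second} and integrating in $h$, we get
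$$
\|F(f)\|_{\dot H^\si}^2\les\|f\|_{\dot H^\si}^2+\int_{\{f'\ne0\}}|f'|^{2\si}|f|^{-\alpha}dx.
$$
It suffices to bound the last integral with $f$ replaced by one of its components $v$.

Let $I$ be a connected component of $\{v'\ne0\}$, and put
$$
m=\max_I|v'|,\qquad G_I^2=\iint_{I\times I}\frac{|v'(x)-v'(y)|^2}{|x-y|^{2\si-1}}dxdy.
$$
Since $v$ is monotone on $I$ and $|v|\le1$,
$$\int_I|v'|^{2\si}|v|^{-\alpha}dx\le m^{2\si-1}\int_{-1}^1|y|^{-\alpha}dy\les m^{2\si-1}.$$
The function $v'$ tends to $0$ at the ends of $I$. So we can take $x_0\in I$ with $|v'(x_0)|=m$, and a nearest point $x_1\in I$ with $|v'(x_1)|=m/2$. From $|v|\le1$ we get $|x_1-x_0|\le4/m$. The embedding of $H^{\si-1}$ into $C^{\si-3/2}$ on the interval between these points gives
$$m\les|x_1-x_0|^{\si-3/2}G_I\les m^{3/2-\si}G_I.$$
Hence $m^{2\si-1}\les G_I^2$. Since $\sum_IG_I^2\les\|v\|_{\dot H^\si}^2$, the lemma follows.
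\end{proof}

\subsection{Weighted versions}
We need weights both in $r$ and in the frequency, with constants that are uniform in the order.

\begin{lem}\label{lem-wchain}
Let $F$ and $s_0$ be as in Theorem \ref{th-1}. For $V\in\cH^{s_0}$ with values in $\R^4$, and uniformly for $s\in[3/2,s_0]$, we have
\begin{align}
\|F(V)\|_{\cH^s}&\les\|V\|_{L^\infty}^{p-1}\|V\|_{\cH^s},\label{eq-ch1}\\
\sum_j2^{2js}j^{-1}[F(V)]_j^2&\les\|V\|_{L^\infty(B_R)}^{2(p-1)}\sum_j2^{2js}j^{-1}[V]_j^2,\label{eq-ch2}\\
\sum_j2^{2js}[F(V)]_{j,\ga}^2&\les\|rV\|_{L^\infty}^{2(p-1)}\sum_j2^{2js}[V]_{j,-\ga}^2.\label{eq-ch3}
\end{align}
\end{lem}

\begin{proof}
Fix $\si$ with $s_0<\si<\min(2,p+1/2)$, and let $v=V^{(i)}$. On $\Sigma_i$ we have $F(V)=(F(v)-F(S_jv))+F(S_jv)$. By \eqref{eq-c} and Lemma \ref{lem-chain},
\begin{align*}
c_{ij}(F(V))&\les\|F(v)-F(S_jv)\|_{L^2}+2^{-\si j}\|F(S_jv)\|_{H^\si}\\
&\les\|V\|_{L^\infty(\Sigma_i)}^{p-1}\sum_l\min(1,2^{\si(l-j)})\,c_{il}(V).
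\end{align*}
Take the appropriate weighted $\ell^2$ norm in $i$. For \eqref{eq-ch3}, use here that $\|V\|_{L^\infty(\Sigma_i)}^{p-1}\les i^{-2\ga}\|rV\|_{L^\infty}^{p-1}$. There is $\delta>0$, independent of $s$, such that
$$2^{(j-l)s}\min(1,2^{\si(l-j)})\bigl(1+(l/j)^{1/2}\bigr)\les2^{-\delta|j-l|}.$$
Young's inequality for sequences now gives all three estimates.
\end{proof}

\section{Space-time estimates on Kerr black holes}\label{sec-st}
Let $L=|g^{00}|^{-1}\Box_g$, so that the coefficient of $\pa_t^2$ in $L$ is $1$. The functions $|g^{00}|^{\pm1}$ are bounded together with all their $Z$ derivatives. We denote by $W(t)h$ the solution of $Lw=0$ with data $(0,h)$. The solution of $Lw=f$ with zero data is then $\int_0^tW(t-t')f(t')dt'$.

\subsection{Local energy estimates}\label{sec-LE}
We rely on three known results. The first is energy boundedness together with the local energy estimate that degenerates at the trapped set. Here $\pa^{\le k}$ stands for all space-time derivatives of order at most $k$.

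\begin{lem}[\cite{DRSR}, \cite{DHRT1}]\label{lem-DRSR}
There is a compact interval $J\subset(r_+,\infty)$, depending only on $M$ and $a$, with the following property. Let $k\ge0$ be an integer, $R>\max J$, and $B_R'=\{x\in B_R:r\notin J\}$. Let $w$ be a smooth solution of $\Box_gw=f$ whose data $(w_0,w_1)$ are supported in $B_R$, with $f$ supported in $(0,\infty)\times(B_R'\cap\{r\ge r_0\})$. Then
\begin{equation}\label{eq-DRSR}
\|\pa^{\le k+1}w\|_{L^\infty L^2(B_R)}+\|\pa^{\le k+1}w\|_{L^2L^2(B_R')}+\|\pa^{\le k}w\|_{L^2L^2(B_R)}\les E_k,
\end{equation}
where $E_k=\|w_0\|_{H^{k+1}}+\|w_1\|_{H^k}+\|\pa^{\le k}f\|_{L^2L^2}$.
\end{lem}

For $f=0$, this is contained in \cite[Theorems 3.1 and 3.2]{DRSR}. For the inhomogeneous form, see \cite[Section 3 and Appendix D]{DHRT1}. When $k=0$, the source enters there through $\iint((|\pa w|+|w|)|f|+|f|^2)$, and our support condition allows the first term to be absorbed by the Cauchy--Schwarz inequality. Higher orders are obtained in those papers by commuting with the Killing fields and the red-shift field, and by elliptic estimates. Their time functions differ from ours, which is immaterial because the data, the source and the norms are confined to a bounded range of $r$. Our only requirement on $r_0$ is that $r_0<\min J$.

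The second result concerns large $r$. Let $\Box$ be the flat wave operator, and put
$$\tilde L=\Box+\chi_1(r/R_0)(L-\Box)\quad\text{on }\R^{1+3},$$
where $\chi_1$ is a smooth cutoff that vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. With $D_m=\{2^m\le1+r<2^{m+1}\}$, define
$$
\|v\|_{LE}=\sup_{m\ge0}2^{-m/2}\bigl\||\pa v|+2^{-m}|v|\bigr\|_{L^2L^2(D_m)},\qquad
\|f\|_{LE^*}=\sum_{m\ge0}2^{m/2}\|f\|_{L^2L^2(D_m)}.
$$

\begin{lem}[\cite{MS}, \cite{W1}]\label{lem-far}
If $R_0$ is large, then for $k=0,1,2$ and $\tilde Lv$ supported in $\{r\ge R_0\}$,
$$
\sum_{|\alpha|\le k}\bigl(\|\pa Z^\alpha v\|_{L^\infty L^2}+\|Z^\alpha v\|_{LE}\bigr)
\les\sum_{|\alpha|\le k}\bigl(\|\pa Z^\alpha v(0)\|_{L^2}+\|Z^\alpha\tilde Lv\|_{L^1L^2+LE^*}\bigr).
$$
\end{lem}

The case $k=0$ is the local energy estimate for small, asymptotically flat perturbations of $\Box$. To pass to $k=1,2$, note from \eqref{eq-BL} that $L-\Box$ is, for large $r$, the sum of a rotation invariant operator whose coefficients are symbols of order $-1$ and an operator whose coefficients are symbols of order $-2$. Neither contains $\pa_t^2$. Therefore
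$$|[\tilde L,Z^\alpha]v|\les r^{-2}1_{r\ge R_0/2}\sum_{|\alpha'|\le|\alpha|}|\pa Z^{\alpha'}v|.$$
The $LE^*$ norm of the right side is $O(R_0^{-1})\sum\|Z^{\alpha'}v\|_{LE}$, and it can be absorbed.

We now fix such an $R_0>\max J$, and then $i_0$ with $r_++i_0\ge4R_0$. From here on, $R=r_++i_0+2$ as in Section \ref{sec-chain}.

The third result is Dyatlov's decay estimate for high frequency waves on logarithmic time scales. It holds for all $|a|<M$. We state it in $\{r>r_0\}$, where our coordinates are those of Boyer and Lindquist.

\begin{lem}[{\cite[Theorem 1]{Dy}}]\label{lem-Dy}
There is $\nu>0$ such that, for any $\chi\in C_0^\infty(\{r>r_0\})$ and any $\Lambda,N>0$,
$$
\|\chi\,\pa W(t)\chi P_mh\|_{L^2}\le C_{\chi,\Lambda,N}\bigl(2^{m/2}e^{-\nu t}+2^{-Nm}\bigr)\|h\|_{L^2},\qquad m\ge1,\quad 0\le t\le\Lambda m.
$$
\end{lem}

\subsection{The loss at the trapped set}

\begin{lem}\label{lem-log}
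Let $w$, $f$ and $E_k$ be as in Lemma \ref{lem-DRSR}, with $f$ supported in $\{r\ge R_0\}$. Then, for $j\ge1$ and $k=0,2$,
\begin{equation}\label{eq-log}
\bigl\|[\pa w]_j\bigr\|_{L^2(0,\infty)}\les j^{1/2}2^{-kj}E_k+2^{-10j}E_2.
\end{equation}
\end{lem}

\begin{proof}
Take radial cutoffs $\chi,\tilde\chi\in C_0^\infty(\{r_0<r<R_0\})$, with $\chi=1$ near $\{r\in J\}$ and $\tilde\chi=1$ on the support of $\chi$. Put $\ell=15j/\nu$. We first claim that
\begin{equation}\label{eq-escape}
[\tilde\chi\,\pa W(t)\tilde\chi h]_j\les2^{-10j}\|h\|_{H^1},\qquad\ell\le t\le\ell+1.
\end{equation}
Let $\|h\|_{H^1}=1$ and write $h=\sum_mP_mh$.
\begin{itemize}
\item For $m\le j/2$, we use \eqref{eq-c} and \eqref{eq-DRSR} with $k=20$. The $m$-th term is $O(2^{20(m-j)})$.
\item For $m\ge10j$, the same estimates with $k=0$ give $O(2^{-m})$.
\item For $j/2<m<10j$, we have $t\le(1+30/\nu)m$. Lemma \ref{lem-Dy} gives $O(2^{m/2}e^{-15j}+2^{-20m})$.
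\end{itemize}
Each of the three sums is $O(2^{-10j})$, which proves \eqref{eq-escape}.

By \eqref{eq-c} and \eqref{eq-DRSR}, the function $(1-\chi)w$ contributes $O(2^{-kj}E_k)$ to \eqref{eq-log}. It remains to treat $z=\chi w$. It solves $\Box_gz=G$, where $G=[\Box_g,\chi]w$ is supported in $B_R'\cap\{r>r_0\}$ and satisfies
$$\|\pa^{\le k}G\|_{L^2L^2}\les E_k.$$
The times $t\le\ell+2$ contribute $O(j^{1/2}2^{-kj}E_k)$, by the $L^\infty L^2$ bound in \eqref{eq-DRSR}.

Fix $t>\ell+2$. Choose $\eta\in C_0^\infty(t-\ell-1,t+1)$, equal to $1$ on $[t-\ell,t]$, with derivatives bounded independently of $t$ and $j$. Let $z_1,z_2$ have zero data and solve
$$\Box_gz_1=\eta G,\qquad Lz_2=[L,\eta]z.$$
Then $\eta z=z_1+z_2$, and so $\pa z(t)=\tilde\chi\pa z_1(t)+\tilde\chi\pa z_2(t)$. Lemma \ref{lem-DRSR} applies to $z_1$, and its $L^\infty L^2$ bound gives
$$
[\tilde\chi\pa z_1(t)]_j^2\les2^{-2kj}\int_{t-\ell-1}^{t+1}\|\pa^{\le k}G(t')\|_{L^2}^2dt'.
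$$
Before time $t$, the source of $z_2$ is supported in $[t-\ell-1,t-\ell]\times\operatorname{supp}\chi$. Duhamel's formula and \eqref{eq-escape} give
$$
[\tilde\chi\pa z_2(t)]_j^2\les2^{-20j}\int_{t-\ell-1}^{t-\ell}\|\pa^{\le2}w(t')\|_{L^2(B_R)}^2dt'.
$$
We integrate the resulting bound for $[\pa z(t)]_j^2$ over $t>\ell+2$. By Fubini's theorem and \eqref{eq-DRSR}, the result is $O((\ell+2)2^{-2kj}E_k^2+2^{-20j}E_2^2)$.
\end{proof}

Next we join the two regions. For an interval $I\subset[0,T]$, put
$$
\|V\|_{X_j(I)}^2=\sup_{t\in I}\br{V}_j^2+\int_I\bigl(j^{-1}[V]_j^2+A_T^{-1}[V]_{j,-\ga}^2\bigr)dt.
$$

\begin{prp}\label{prp-lin}
Let $\Box_gu=f_1+f_2$ on $[0,T]\times\Sigma$ with data $(u_0,u_1)$, where $f_1$ is supported in $B_R$ and $f_2$ in $\{r\ge4R_0\}$. Set
$$
N_k=\|u_0\|_{\cH^{k+1}}+\|u_1\|_{\cH^k}+\|f_1\|_{L^1_T\cH^k}+A_T^{1/2}\|r^\ga f_2\|_{L^2_T\cH^k}.
$$
Then, for $k=0,1,2$,
\begin{equation}\label{eq-en}
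\|\pa u\|_{L^\infty_T\cH^k}+A_T^{-1/2}\sum_{|\alpha|\le k}\|r^{-\ga}Z^\alpha\pa u\|_{L^2_TL^2(r\ge4R_0)}\les N_k.
\end{equation}
If moreover $N_k\le2^{kl}B$ for $k=0,1,2$, with some $l\ge1$ and $B\ge0$, then
\begin{equation}\label{eq-jl}
\|\pa u\|_{X_j([0,T])}\les\min\bigl(2^{5(l-j)/4},2^{2(l-j)}\bigr)B,\qquad j\ge1.
\end{equation}
\end{prp}

\begin{proof}
By approximation, we may take the data and the sources smooth. We continue the solution past $T$ with zero sources. For functions supported in $\{r\ge R_0\}$, we have
\begin{equation}\label{eq-KSS}
\begin{aligned}
\|r^{-\ga}\pa v\|_{L^2_TL^2}&\les A_T^{1/2}\bigl(\|\pa v\|_{L^\infty L^2}+\|v\|_{LE}\bigr),\\
\|1_{[0,T]}f\|_{L^1L^2+LE^*}&\les A_T^{1/2}\|r^\ga f\|_{L^2_TL^2}.
\end{aligned}
\end{equation}
As in \cite{KSS}, this follows by using the $LE$ and $LE^*$ norms for $r\le1+T$, and the other two norms for $r>1+T$, because $\sum_{1\le2^m\le2+T}2^{m(2-p)}\les A_T$.

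Split the data smoothly into a part supported in $B_{4R_0}$ and a part supported in $\{r\ge3R_0\}$. Let $v$ solve $\tilde Lv=|g^{00}|^{-1}f_2$ with the second part as data. By \eqref{eq-KSS}, the norms of $v$ in Lemma \ref{lem-far} are $O(N_k)$. Let $\beta(r)$ be smooth, equal to $0$ for $r\le R_0$ and to $1$ for $r\ge2R_0$. Then
$$u=\beta v+w+w',\qquad\Box_gw=-[\Box_g,\beta]v,\qquad\Box_gw'=f_1,$$
where $w$ has the first part of the data and $w'$ has zero data.

In $\{r\le2R_0\}$, the function $v$ vanishes for small $t$ and solves $\tilde Lv=0$. The equation expresses its higher time derivatives through spatial derivatives of $v$ and $\pa_tv$. Hence $\|\pa^{\le k}[\Box_g,\beta]v\|_{L^2L^2}\les N_k$, and Lemmas \ref{lem-DRSR} and \ref{lem-log} apply to $w$ with $E_k\les N_k$. For $w'$, we use the homogeneous case of these lemmas, Duhamel's formula and Minkowski's inequality. Adding the three pieces, we obtain
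\begin{gather}
\|\pa u\|_{L^\infty H^k(B_R)}+\|(u,\pa u)\|_{L^2H^k(B_R')}\les N_k,\qquad k=0,1,2,\label{eq-n1}\\
\bigl\|[\pa u]_j\bigr\|_{L^2}\les\min\bigl(N_1,\ j^{1/2}N_0+2^{-10j}N_2,\ j^{1/2}2^{-2j}N_2\bigr).\label{eq-n2}
\end{gather}
The bound by $N_1$ comes from the last term on the left of \eqref{eq-DRSR}.

Now $\tilde L(\beta u)=\beta|g^{00}|^{-1}(f_1+f_2)+[L,\beta]u$, and \eqref{eq-n1} controls the commutator. Lemma \ref{lem-far} and \eqref{eq-KSS}, together with \eqref{eq-n1}, give \eqref{eq-en}.

By \eqref{eq-c} and \eqref{eq-en}, the first and third parts of the $X_j$ norm are bounded by $C\min(1,2^{2(l-j)})B$. For the second part we use \eqref{eq-n2}. If $j\ge l$, its third entry is at most $j^{1/2}2^{2(l-j)}B$. If $l/5\le j<l$, its second entry is at most $2j^{1/2}B$. If $j<l/5$, its first entry is at most $2^lB\le2^{5(l-j)/4}B$.
\end{proof}

\subsection{Estimates of time-dependent order}
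In the next estimate, the same factor $j^{-1}$ appears on both sides. This is what allows us to use the chain rule \eqref{eq-ch2}.

\begin{prp}\label{prp-lose}
Let $3/2<s_0<2$ and $0\le\kappa\in L^1(0,T)$, and suppose that
$$s(t):=s_0-\int_0^t\kappa(t')dt'\ge3/2\quad\text{on }[0,T].$$
Define
$$
\|V\|_{X}^2=\sup_{0\le t\le T}\|V(t)\|_{\cH^{s(t)}}^2+\int_0^T\sum_j2^{2js(t)}\bigl(j^{-1}[V]_j^2+A_T^{-1}[V]_{j,-\ga}^2\bigr)dt.
$$
If $\Box_gu=f\in L^1_T\cH^1$ with data $(u_0,u_1)$, then
\begin{equation}\label{eq-lose}
\|\pa u\|_X^2\les\|u_0\|_{\cH^{s_0+1}}^2+\|u_1\|_{\cH^{s_0}}^2
+\int_0^T\sum_j2^{2js(t)}\Bigl(\frac{[f]_j^2}{j\kappa(t)}+A_T[f]_{j,\ga}^2\Bigr)dt.
\end{equation}
Here $0/0=0$, and the constant is independent of $\kappa$ and $T$.
\end{prp}

\begin{proof}
For each $l\ge1$, partition $[0,T]$ into the finitely many consecutive intervals
$$I_{l,m}=\{t\in[0,T]:m\le l(s_0-s(t))<m+1\},\qquad m=0,1,\dots.$$
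By construction,
\begin{equation}\label{eq-I}
2^{ls(t)}\simeq2^{ls_0-m}\ \text{ on }I_{l,m},\qquad\int_{I_{l,m}}l\kappa\,dt\le1.
\end{equation}
Let $u_{l,m}$ solve $\Box_gu_{l,m}=1_{I_{l,m}}Q_lf$, with data $(Q_lu_0,Q_lu_1)$ if $m=0$ and zero data otherwise. Put $U_l=\sum_mu_{l,m}$. Then $u=\sum_lU_l$ in the energy norm, and $u_{l,m}$ vanishes on $I_{l,m'}$ for $m'<m$.

By \eqref{eq-Q}, the estimate \eqref{eq-jl} applies to $u_{l,m}$, with $B$ a constant multiple of
$$
B_{l,m}=1_{m=0}\bigl(2^l\br{u_0}_l+\br{u_1}_l\bigr)+\int_{I_{l,m}}[f]_l\,dt+\Bigl(A_T\int_{I_{l,m}}[f]_{l,\ga}^2dt\Bigr)^{1/2}.
$$
The Cauchy--Schwarz inequality and \eqref{eq-I} give
$$\Bigl(\int_{I_{l,m}}[f]_l\,dt\Bigr)^2\le\int_{I_{l,m}}\frac{[f]_l^2}{l\kappa}dt.$$
Set $d_{l,m}=2^{ls_0-m}B_{l,m}$. By \eqref{eq-norm} and \eqref{eq-I}, the sum $\sum_{l,m}d_{l,m}^2$ is bounded by a constant times the right side of \eqref{eq-lose}.

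Let $\delta=\min(1/4,2-s_0)$. Since $3/2\le s(t)\le s_0$,
$$2^{js(t)}\min\bigl(2^{5(l-j)/4},2^{2(l-j)}\bigr)\le2^{-\delta|j-l|}2^{ls(t)}.$$
Hence \eqref{eq-jl} and \eqref{eq-I} yield
$$
\|2^{js(t)}\pa U_l\|_{X_j(I_{l,m'})}\les2^{-\delta|j-l|}\sum_{m\le m'}2^{m-m'}d_{l,m}.
$$
Taking the $\ell^2$ norm in $m'$ and using Young's inequality, we get
$$
\|2^{js(t)}\pa U_l\|_{X_j([0,T])}\les2^{-\delta|j-l|}\Bigl(\sum_md_{l,m}^2\Bigr)^{1/2}.
$$
We sum in $l$ and use Young's inequality once more, now in $j$. With \eqref{eq-norm}, this gives
$$
\|\pa u\|_X^2\les\sum_j\|2^{js(t)}\pa u\|_{X_j([0,T])}^2\les\sum_{l,m}d_{l,m}^2,
$$
and \eqref{eq-lose} follows.
\end{proof}

\section{Proof of Theorem \ref{th-1}}\label{sec-ex}

\subsection{Local wellposedness}
Let $u^0$ be the linear solution with data $(u_0,u_1)$. Interpolating the homogeneous case of \eqref{eq-en} between $k=0$ and $k=2$, we find
$$
\|\pa u^0(t)\|_{\cH^{s_0}}\les\ep,\qquad\|\pa W(t)h\|_{\cH^s}\les\|h\|_{\cH^s}\quad(s=0,s_0),
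$$
uniformly in $t\ge0$. By density, these functions are continuous in $t$. For $V=\pa u$, the problem \eqref{eq-main} becomes
\begin{equation}\label{eq-int}
V(t)=\pa u^0(t)+\int_0^t\pa W(t-t')\bigl(|g^{00}|^{-1}F(V(t'))\bigr)dt'.
\end{equation}
We have \eqref{eq-ch1}, the embedding $\cH^{s_0}\subset L^\infty$, and
$$\|F(V)-F(\tilde V)\|_{L^2}\les(\|V\|_{L^\infty}+\|\tilde V\|_{L^\infty})^{p-1}\|V-\tilde V\|_{L^2}.$$
So for small $T$, the right side of \eqref{eq-int} is a contraction on a closed ball of $L^\infty_T\cH^{s_0}$, equipped with the complete metric of $L^\infty_TL^2$. The fixed point lies in $C([0,T];\cH^{s_0})$, because $F(V)\in L^1_T\cH^{s_0}$. The $L^2$ estimate also gives uniqueness.

The same argument continues the solution of \eqref{eq-int} as long as its $\cH^{s_0}$ norm remains bounded. By \eqref{eq-ch1} and Gronwall's inequality,
$$\|\pa u(t)\|_{\cH^{s_0}}\le C\ep\exp\Bigl(C\int_0^t\|\pa u(t')\|_{L^\infty}^{p-1}dt'\Bigr).$$
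Thus, if the maximal time of existence $T_*$ is finite, then $\pa u$ is unbounded on $[0,T_*)\times\Sigma$.

\subsection{Global and long time existence}
For $T<T_*$, put
$$
b(t)=\|\pa u(t)\|_{L^\infty(B_R)},\qquad
Y(T)=\sup_{0\le t\le T}\|r\pa u(t)\|_{L^\infty}+\|b\|_{L^2(0,T)}.
$$
By \eqref{eq-Sob}, $Y$ is continuous and $Y(0)\les\ep$. We claim that there are constants $C_0,c_0>0$ with $Y(0)\le C_0\ep$ such that
\begin{equation}\label{eq-boot}
\ep^{p-1}A_T\le c_0\ \text{ and }\ Y(T)\le2C_0\ep\quad\Longrightarrow\quad Y(T)\le C_0\ep.
\end{equation}

We apply Proposition \ref{prp-lose} with
$$\kappa(t)=Kb(t)^{2(p-1)},$$
where $K$ is a constant to be chosen. The integral $\int_0^Tb^{2(p-1)}dt$ is at most $\|b\|_{L^\infty}^{2p-4}\|b\|_{L^2}^2$ if $p\ge2$, and at most $T^{2-p}\|b\|_{L^2}^{2(p-1)}$ if $p<2$. Since $A_T\ge1$, the hypotheses of \eqref{eq-boot} imply in both cases that
\begin{equation}\label{eq-total}
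\int_0^T\kappa\,dt\les KA_TY(T)^{2(p-1)}\le K(2C_0)^{2(p-1)}c_0^2.
\end{equation}
The constant $c_0$ will be chosen last, so small that $s(t)\ge s_1$ on $[0,T]$.

The norm $\|\pa u\|_X$ is finite, because $\pa u\in C([0,T];\cH^{s_0})$. We insert \eqref{eq-ch2} and \eqref{eq-ch3}, with $s=s(t)$, into \eqref{eq-lose}. The factor $b^{2(p-1)}$ in \eqref{eq-ch2} cancels against $\kappa$, and we get
\begin{equation}\label{eq-close}
\|\pa u\|_X^2\le C_1\ep^2+C_1\bigl(K^{-1}+A_T^2Y(T)^{2(p-1)}\bigr)\|\pa u\|_X^2.
\end{equation}
Since $s(t)\ge s_1$, \eqref{eq-Sob} also gives $Y(T)\le C_2\|\pa u\|_X$. The constants $C_1$ and $C_2$ do not depend on $K$, $C_0$, $c_0$ or $T$.

Now take $K=4C_1$, and take $C_0\ge C_2(2C_1)^{1/2}$ large enough that $Y(0)\le C_0\ep$. Then choose $c_0$ so small that \eqref{eq-total} gives $\int_0^T\kappa\,dt\le s_0-s_1$, and that $C_1(2C_0)^{2(p-1)}c_0^2\le1/4$. The estimate \eqref{eq-close} yields
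\begin{equation}\label{eq-final}
\|\pa u\|_X^2\le2C_1\ep^2,
\end{equation}
which proves \eqref{eq-boot}.

By continuity, $Y(T)\le C_0\ep$ and \eqref{eq-final} hold for all $T<T_*$ with $\ep^{p-1}A_T\le c_0$. The quantity $A_T$ is bounded if $p>2$, equals $1+\log(1+T)$ if $p=2$, and is $O((1+T)^{2-p})$ if $p<2$. For small $c$ and $\ep_0$, the condition $\ep^{p-1}A_T\le c_0$ therefore holds for every $T<T_\ep$. The continuation criterion gives $T_*\ge T_\ep$, and the stated bounds follow from \eqref{eq-final} and $s(t)\ge s_1$. \qed

\section{Blow up and upper bound of the lifespan}\label{sec-bu}
We prove Theorem \ref{th-2} by the test function method of \cite{YZ} and \cite{ZH}, in the form used in \cite[Section 6]{HW}. We work in Boyer--Lindquist coordinates, where $\pa_\tau=\pa_t$. Let $r_*$ satisfy $dr_*/dr=(r^2+a^2)/\Delta_r$. Then $e^{r_*}\simeq(r-r_+)^{c_*}$ near $r_+$, for some $c_*>0$. Put $p'=p/(p-1)$ and fix $\la\ge p'/c_*$.

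\begin{lem}\label{lem-test}
There is a smooth axisymmetric function $\Phi$ on $\{r>r_+\}$ such that
$$
(\pa_r\Delta_r\pa_r+\Delta_{\Sp^2})\Phi=\la^2\cA\Phi,\qquad0<\Phi\les r^{-1}e^{\la r_*}.
$$
\end{lem}

\begin{proof}
Let $\Theta>0$ be the first eigenfunction of $-\Delta_{\Sp^2}-\la^2a^2\sin^2\theta$. Its eigenvalue $\mu\ge-\la^2a^2$ is simple, so $\Theta$ is axisymmetric. For $\Phi=\cR(r)\Theta$, the equation becomes
\begin{equation}\label{eq-ode}
(\Delta_r\cR')'=\Bigl(\frac{\la^2(r^2+a^2)^2}{\Delta_r}+\mu\Bigr)\cR.
\end{equation}
The coefficient on the right is positive, since $\Delta_r<r^2+a^2$.

Put $\varrho=(r^2+a^2)^{1/2}$ and $y=\varrho\cR$. In the variable $r_*\in\R$, \eqref{eq-ode} reads
$$
\pa_{r_*}^2y=(\la^2+V)y,\qquad V=\mu\Delta_r\varrho^{-4}+\varrho^{-1}\pa_{r_*}^2\varrho\in L^1(dr_*).
$$
We take $y=e^{\la r_*}z$, where $z$ is the bounded solution of the Volterra equation
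$$z(r_*)=1+\int_{-\infty}^{r_*}\frac{1-e^{-2\la(r_*-\xi)}}{2\la}V(\xi)z(\xi)d\xi.$$
This gives the upper bound. As $r_*\to-\infty$, we have $z\to1$ and $\pa_{r_*}z\to0$. Hence $\cR$ and $\cR'$ are positive near $r_+$, and by \eqref{eq-ode} they remain positive.
\end{proof}

Let $u$ be as in Theorem \ref{th-2}. Since $\pa_tu$ is bounded, $u$ solves a linear wave equation with a bounded first order coefficient. It is therefore supported in the causal future of $\{0\}\times\operatorname{supp}\psi$. In particular, it vanishes near $\{t=0,\ r\le r_0\}$. We have $t\le\tau$, with equality for $r\ge r_0$. Extending $u$ by zero to $\{t<0\le\tau\}$, we obtain a solution on $\{0\le\tau\le T,\ r>r_+\}$.

The function $h=(r^2+a^2)/\Delta_r-a^2/(r^2+a^2)$ satisfies $\Delta_rh^2\le\cA$. So the covectors $d\tau\pm h\,dr$ are causal, and the functions $\tau\pm\int h\,dr$ do not decrease along future causal curves. As $r_*-\int h\,dr$ is bounded, it follows that
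\begin{equation}\label{eq-supp}
\operatorname{supp}u\subset\{|r_*|\le\tau+C\}.
\end{equation}

Set $I(\tau)=\iint\cA\Phi u\,drd\omega$, where $d\omega$ is the measure on $\Sp^2$. We multiply the equation by $\rho^2\Phi$ and integrate, using \eqref{eq-BL}. The terms containing $\pa_\varphi$ drop out because $\Phi$ is axisymmetric, and by \eqref{eq-supp} there are no boundary terms. Lemma \ref{lem-test} gives
$$
I''-\la^2I=\iint\rho^2\Phi|\pa_\tau u|^pdrd\omega\ge0,\qquad I(0)=0,\quad I'(0)=c_\psi\ep,
$$
with $c_\psi>0$. Thus $e^{\la\tau}(I'-\la I)$ is nondecreasing, and $I'\ge\la I$. The function $H=e^{-\la\tau}(I'+\la I)$ consequently satisfies
$$
H'=e^{-\la\tau}\iint\rho^2\Phi|\pa_\tau u|^pdrd\omega,\qquad c_\psi\ep\le H\le2e^{-\la\tau}I'.
$$
By H\"older's inequality and \eqref{eq-supp},
$$
H\le2(H')^{1/p}\Bigl(e^{-\la\tau}\iint_{r_*\le\tau+C}\Phi\cA^{p'}\rho^{-2(p'-1)}drd\omega\Bigr)^{1/p'}.
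$$
The integrand is $O(re^{\la r_*}(r^2/\Delta_r)^{p'})$, which is bounded near $r_+$ by the choice of $\la$. The expression in parentheses is therefore $O(1+\tau)$, and
$$H'\gtrsim(1+\tau)^{1-p}H^p\quad\text{a.e. on }[0,T].$$
Dividing by $H^p$ and integrating, we arrive at
$$\int_0^T(1+\tau)^{1-p}d\tau\les H(0)^{1-p}\les\ep^{1-p}.$$
This is the assertion of Theorem \ref{th-2}. \qed

\end{document}
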